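# Efficient detection of a planted clique needs $(n/k)^3$ queries

Claude

*Autonomous unpublished manuscript*

## Abstract

A clique of size $k\ge\sqrt n\log n$ planted in a random graph can be detected with about $(n/k)^2$ edge queries. All known polynomial-time algorithms use about $(n/k)^3$. We prove that the planted clique conjecture, assumed at all constant edge densities, forces this gap. Every polynomial-time algorithm, with unrestricted adaptivity, needs $(n/k)^{3-o(1)}$ queries. In particular, the known $\tilde O(n^{3/2})$-time algorithm at $k\approx\sqrt n$ is essentially optimal. This answers questions of Mardia–Asi–Chandrasekher and Mardia–Verchand–Wein, and establishes the hard phase conjectured by Huleihel–Mazumdar–Pal.

More precisely, we determine the best polynomial-time distinguishing advantage at every query budget, up to a factor $n^{o(1)}$. Under the partite version of the conjecture we also prove an adaptive lower bound for arbitrary planted graphs. It is tight for large dense graphs, for large dense bipartite graphs of any aspect ratio, and for their disjoint unions.

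## 1. Introduction

Fix $0<q<p\le1$. In the planted model $G(n,k,p,q)$, a $k$-set $T\subseteq[n]$ is chosen uniformly. Independently, pairs inside $T$ are edges with probability $p$ and all other pairs with probability $q$. The case $p=1$ is the planted clique model.

An algorithm inspects the graph through edge queries, each of which may depend on earlier answers. Its *advantage* is the absolute difference between its acceptance probabilities under the planted model and under the null model $G(n,q)$. Throughout,
$$s=n/k .$$

### 1.1 Previous results

- Rácz and Schiffer [RS] showed that, with unlimited computation, detecting a planted clique takes $\tilde\Theta(s^2)$ queries and recovering it takes $\tilde\Theta(s^2+n)$.
- Mardia, Asi and Chandrasekher [MAC] gave algorithms for $k\ge C\sqrt{n\log n}$ that detect in time $\tilde O(s^3)$ and recover in time $\tilde O(s^3+n)$. From the planted clique conjecture they derived a matching lower bound for *non-adaptive* algorithms with *rectangular* query sets. They asked whether adaptive or non-rectangular algorithms can be polynomially faster.
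- Huleihel, Mazumdar and Pal [HMP] extended both detection algorithms to general $p,q$. They conjectured that no polynomial-time algorithm succeeds between $s^2$ and $s^3$ queries.
- Mardia, Verchand and Wein [MVW] proved this for *non-adaptive low-degree* tests. They wrote that a reduction handling arbitrary non-adaptive query sets "appears to be beyond the reach of current techniques". They left adaptivity open, and named as their "ideal goal" a proof that the algorithm of [MAC] is essentially optimal under the planted clique conjecture.
- Huleihel [H] studied non-adaptive detection of arbitrary planted graphs and proved information-theoretic lower bounds. The same gap appears there. For $K_{a,b}$ with $C\log n\le a\le b$ and $b\ge C\sqrt{n\log n}$, his quasi-polynomial test uses $\tilde O(n^2/(ab))$ queries and his polynomial-time test uses $\tilde O(n^3/(ab^2))$.

To my knowledge, the best previous exponent in a detection lower bound against general polynomial-time algorithms was that of the information-theoretic bound $s^2$. Any improvement must be conditional at present: if P = NP, the algorithm of [RS] can be run in polynomial time.

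### 1.2 Assumptions

An *efficient* algorithm is a sequence of randomized polynomial-time algorithms, with polynomial-length advice allowed. As usual, algorithms may toss biased coins. We assume without loss of generality that they never repeat a query.

**Conjecture PC$(q)$.** For every $c>0$ and every sequence $K\le N^{1/2-c}$, every efficient algorithm has advantage $o(1)$ in distinguishing $G(N,q)$ from $G(N,K,1,q)$, given the whole graph.

By *the planted clique conjecture* we mean PC$(q)$ for every constant $q\in(0,1)$. This is the form used in [HWX] and stated in [BBH].

In the *partite* model, the vertices are split into known parts of equal size, and the clique consists of one independent uniform vertex from each part. The *partite planted clique conjecture* is the same assertion for this model, again at every constant density. This variant was introduced by Brennan and Bresler [BB].

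### 1.3 New results

**Theorem 1.** Assume the planted clique conjecture. Fix $0<q<p\le 1$ and $c,\varepsilon>0$, and let $\sqrt n\le k\le n^{1-c}$. For all large $n$, an efficient adaptive algorithm making at most $Q\ge1$ queries distinguishes $G(n,q)$ from $G(n,k,p,q)$ with advantage at most $n^{\varepsilon}\Delta$, where
$$\Delta=\frac{\sqrt Q}{s^2}+\frac{Q}{s^3}.$$
Conversely, if $k\ge\sqrt n\log n$, an efficient non-adaptive algorithm with at most $Q$ queries has advantage $\Omega(\min\{1,\Delta\}/\log n)$.

So constant advantage requires $s^{3-o(1)}$ queries, and hence that much time. This completes the phase diagram of [HMP].

Recovering the clique yields a detection algorithm: check whether $O(\log n)$ of the output vertices form a clique. Together with the $\Omega(n)$ bound of [RS], this shows that the recovery time $\tilde O(s^3+n)$ of [MAC] is also optimal up to $n^{o(1)}$.

Next, let $\Gamma$ be any graph without isolated vertices. As in [H], it is planted by adding a uniformly random copy to $G(n,q)$. If the $i$-th connected component has $k_i$ vertices and $e_i$ edges, put
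$$\Lambda(\Gamma)=\sum_i k_ie_i .$$

**Theorem 2.** Assume the partite planted clique conjecture. Fix $q\in(0,1)$ and $c,\varepsilon>0$. Let $\Gamma=\Gamma_n$ have at most $n^{1-c}$ vertices. For all large $n$, an efficient adaptive algorithm making at most $Q\ge1$ queries detects $\Gamma$ with advantage at most
$$n^{\varepsilon}\sqrt{Q\,\Lambda(\Gamma)/n^3}.$$

Section 5 shows that the resulting bound of $n^{3-o(1)}/\Lambda(\Gamma)$ queries is tight for broad classes of graphs. In particular, the gap for $K_{a,b}$ in [H] is inherent when $b\le n^{1-c}$.

The proof of Theorem 1 uses the conjecture at a constant density smaller than $q/p$. For non-adaptive algorithms this change of density can be avoided.

**Theorem 3.** Fix $0<q<p\le1$ and $c,\varepsilon>0$, and assume only PC$(q/p)$. For $\sqrt n\le k\le n^{1-c}$, every efficient non-adaptive algorithm with at most $s^{3-\varepsilon}$ queries has advantage $o(1)$ in distinguishing $G(n,q)$ from $G(n,k,p,q)$.

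Thus PC$(1/2)$ alone handles arbitrary non-adaptive query sets for cliques in $G(n,1/2)$. I do not know whether it suffices for the adaptive bound. Whether PC$(1/2)$ implies the conjecture at smaller densities is a question raised in [HWX].

## 2. The idea

Let $A$ be an algorithm making far fewer than $s^3$ queries. We use it to solve a *source* instance with $N$ slightly below $s^2$ vertices and a clique $S$ of size $K\approx N/s\ll\sqrt N$.

Subsampling, as in [MAC], fails because $A$ may touch many more than $N$ vertices. Instead we *fold* the $n$ vertices onto the source by a hidden random map $h$, and declare the preimage of $S$ to be the clique. A query $\{u,v\}$ is answered from the source pair $\{h(u),h(v)\}$. We can make a constant number of independent copies of each source pair, so this works as long as each pair is requested $O(1)$ times.

That fails at vertices queried about $N$ times or more. We answer such queries with fresh coins and *flag* the source vertex involved. The simulation remains exact unless a clique vertex is flagged.

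A run flags far fewer than $s$ vertices, so a non-adaptive algorithm would rarely flag a clique vertex. An adaptive algorithm might do so often. But then many runs produce a short list containing all of $S$, and counting edges inside that list detects the clique. Either way we solve the source instance.

Some ingredients are known. Random many-to-one vertex maps appear in the reduction of [HWX], and graph cloning comes from [BBH]. That heavily queried vertices miss the clique in the non-adaptive case was observed in [MVW]. For fully observed graphs with $k\ll\sqrt n$, optimal advantage bounds were derived from the conjecture by hardness amplification in [HS, NR].

## 3. The reduction

The following statement is unconditional. In this section $p=1$.

**Theorem 4.** Fix $q\in(0,1)$, $c>0$ and $\varepsilon\in(0,1]$. Put
$$\eta=\varepsilon/6,\qquad t=\lceil5/\eta\rceil+1,\qquad r=2t^2,\qquad q_0=q^{r+1}.$$
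Let $s=n/k\ge n^c$. Consider either the ordinary planted clique model with $k\ge\sqrt n$, or the partite model with $k$ parts of size $s$, at density $q$. Suppose that $A$ makes at most $Q$ queries *in expectation under the null*, where $Q\ge n^{-2}$, and has advantage at least
$$\delta=s^{\varepsilon}\left(\frac{\sqrt Q}{s^2}+\frac Q{s^3}\right).$$
Then there is an algorithm $B$, using $\mathrm{poly}(n)$ time and $\mathrm{poly}(n)$ runs of $A$, that solves the same type of problem at density $q_0$ with error probability $o(1)$. Its instance has $N$ vertices and clique size $K$, where
$$N=(1+o(1))s^{2-\eta},\qquad K=(1+o(1))s^{1-\eta}.$$

For large $n$ we have $K\le N^{1/2-\eta/4}$ and $n\le N^{1/c}$. So an efficient $A$ satisfying the hypothesis for infinitely many $n$ refutes the corresponding conjecture.

Implied constants below may depend on $q,c,\varepsilon$.

### 3.1 Cloning

Let $S$ be the source clique, with $S=\emptyset$ under the null. We turn the source graph into graphs $G_0,\dots,G_r$ on $[N]$, treating the pairs independently.

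If a pair is an edge, it becomes an edge in all $r+1$ graphs. Otherwise its $r+1$ indicators are drawn from $\mathrm{Bern}(q)^{\otimes(r+1)}$, conditioned on not all being $1$.

Since $q_0=q^{r+1}$, the following holds given $S$. Every pair inside $S$ is an edge of every $G_j$, and all other indicators are independent $\mathrm{Bern}(q)$.

### 3.2 Folding

Call a pair of distinct source vertices *eligible* if it can lie in the source clique. In the ordinary model every pair is eligible. In the partite model the eligible pairs are those meeting two different parts. An extra symbol $*$ will absorb rounding, so that the simulated clique has size exactly $k$.

**Lemma 5.** There are $N,K$ as in Theorem 4 and an efficiently samplable random map $h:[n]\to[N]\cup\{*\}$ with the following properties, for large $n$ and every possible source clique $S$.

- **(F1)** There is a random set $T$, jointly distributed with $h$, that has exactly the law of the clique in $A$'s problem and satisfies
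$$h^{-1}(S)\subseteq T\subseteq h^{-1}(S\cup\{*\}).$$
- **(F2)** For any $w,w'\in S$ there is a permutation $\sigma$ of $[N]\cup\{*\}$ with $\sigma(w)=w'$ that fixes $*$, preserves $S$ and eligibility, and is such that $\sigma\circ h$ has the same law as $h$.
- **(F3)** Let $u_1,\dots,u_j\in[n]$ be distinct, with $j\le2t$. Let $w_1,\dots,w_j\in[N]\cup\{*\}$, where any two distinct values lying in $[N]$ form an eligible pair. Then
$$\Pr[h(u_i)=w_i\text{ for all }i]\le(3/N)^j.$$

*Proof. Ordinary model.* Put
$$m=\lceil k/s^{1-\eta}\rceil,\qquad K=\lfloor k/m\rfloor,\qquad N=K+\lfloor(n-k)/m\rfloor .$$
Since $k\ge s$, we have $m=(1+o(1))k/s^{1-\eta}$, which gives the stated sizes. Also $k-mK\le n-mN<2m$.

Choose $h$ uniformly among the maps for which every $w\in[N]$ has exactly $m$ preimages. Let $T$ consist of $h^{-1}(S)$ and a uniform $(k-mK)$-subset of $h^{-1}(*)$. Then $|T|=k$, and the law of $T$ is invariant under permutations of $[n]$. This proves (F1).

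A transposition gives (F2). Every fiber has size at most $2m\le2n/N$, so the probability in (F3) is at most $(2m/(n-2t))^j\le(3/N)^j$.

*Partite model.* Put $K=\lceil s^{1-\eta}\rceil$ and $N=Ks$. Independently for each part of $[n]$, choose a uniform source part and a uniform bijection onto it. The symbol $*$ is not used.

The set $T=h^{-1}(S)$ has one independent uniform vertex in each part, which proves (F1). For (F2), swap the parts of $w$ and $w'$ by a bijection matching $w$ with $w'$.

In (F3), the probability is zero if some $w_i=*$. It is also zero if two of the $u_i$ share a part, because their images are then distinct and form an ineligible pair. Otherwise the images are independent and uniform, and the probability is $N^{-j}$. ∎

### 3.3 The algorithm $B$

Set
$$D=\lceil s^{2-2\eta}\rceil,\qquad R=\lceil s^{4-\varepsilon}/Q\rceil,\qquad L=K^2/\log s .$$
Since $\delta\le1$, we have $Q\le s^{3-\varepsilon}$. Therefore
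$$RQ\le2s^{4-6\eta},\qquad R\delta^2\ge s^{\varepsilon},\qquad R\delta\ge s. \tag{1}$$

The algorithm performs $R$ *runs* of $A$. Each run has its own independent map $h$ and its own coins. A vertex of $[n]$ is *saturated* once it has appeared in $D$ earlier queries of the current run. A query $\{u,v\}$ is handled by the first applicable rule.

1. If $h(u)=h(v)$, flag this common value, which may be $*$.
2. If one of $h(u),h(v)$ is $*$, flag the other.
3. If an endpoint is saturated, flag the image of each saturated endpoint.
4. If $\{h(u),h(v)\}$ is ineligible, flag nothing.
5. Otherwise, *request* the source pair $\{h(u),h(v)\}$.

Under rules 1–4 the answer is a fresh $\mathrm{Bern}(q)$ bit. Under rule 5, the $j$-th request for a given pair, counted over all runs, is answered by its indicator in $G_j$. The graph $G_0$ is held back.

Let $W$ be the set of all values flagged in all runs. The algorithm also performs $R$ *control runs* of $A$ on independent $\mathrm{Bern}(q)$ answers. It outputs "planted" exactly when one of the following holds, checked in order.

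- **(a)** Some source pair is requested more than $r$ times. In this case $B$ stops at once.
- **(b)** $*\in W$ or $|W|>L$.
- **(c)** The number of edges of $G_0$ inside $W$ is at least $q\binom{|W|}2+\frac{1-q}2\binom K2$.
- **(d)** The fractions of accepting runs and accepting control runs differ by at least $\delta/4$.

All this takes polynomial time, since $R\le s^4n^2+1$.

**An equivalent experiment.** For the analysis, extend the clones to an infinite sequence $G_0,G_1,G_2,\dots$, independent and identically distributed given $S$. Complete all runs, even if (a) occurs. This experiment agrees with $B$ until (a) occurs. So $B$ outputs "planted" exactly when one of (a)–(d) holds in it. We work in this experiment from now on.

Each request reads an indicator that has not been read before. Given $S$, the maps and the past, its answer is therefore $1$ if the pair lies in $S$, and a fresh $\mathrm{Bern}(q)$ bit otherwise. Consequently:

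> **(I)** Given $S$, the $R$ runs, including their maps and flags, are independent and identically distributed, and are independent of $G_0$.

### 3.4 The null case

Here every answer is a fresh $\mathrm{Bern}(q)$ bit, whichever rule applies. So **the transcripts of the runs are independent of the maps**, however adaptive $A$ is.

Let $Z$ be the total number of queries in the $R$ runs. By (1) and Markov's inequality, with probability $1-o(1)$,
$$Z\le s^{4-5\eta}. \tag{2}$$
For (a) and (b), condition on transcripts satisfying (2). The maps remain independent with their original laws. Note that
$$Z/N^2=O(s^{-3\eta}),\qquad D/N=O(s^{-\eta}).$$

**Event (a).** Form a graph $F$ on $[R]\times[n]$. In the $i$-th copy of $[n]$, include each query of run $i$ at which neither endpoint was saturated. This graph is determined by the transcripts. It has at most $Z$ edges and maximum degree at most $D$, and every request comes from one of its edges.

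Suppose more than $r=2t^2$ edges of $F$ map to one eligible pair. These edges contain a star with $t$ edges or a matching with $t$ edges. Otherwise the endpoints of a maximal matching would cover them with fewer than $2t$ vertices, each of degree less than $t$.

There are at most $2ZD^{t-1}$ stars with $t$ edges in $F$. By (F3), the probability that one has its center mapped to $a$ and all leaves to $b$, for some eligible $\{a,b\}$, is at most
$$N^2\cdot2ZD^{t-1}(3/N)^{t+1}=O\big(Z(D/N)^{t-1}\big)=O\big(s^{4-\eta(t-1)}\big)=o(1).$$

There are at most $(2Z)^t$ oriented matchings with $t$ edges. By (F3) and independence of the maps, the probability that one has all tails mapped to $a$ and all heads to $b$, for some eligible $\{a,b\}$, is at most
$$N^2(2Z)^t(3/N)^{2t}=O\big(s^{4-3\eta t}\big)=o(1).$$
Thus (a) has probability $o(1)$.

**Event (b).** The symbol $*$ is flagged only when both endpoints of a query map to $*$. By (F3), this has probability at most $9Z/N^2=o(1)$.

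Also by (F3), each query falls under rule 1 or 2 with probability $O(1/N)$. At most $2Z/D$ vertices become saturated over all runs. Hence
$$\mathbb E|W|=O(Z/N+Z/D)=O(s^{2-3\eta})=o(L).$$
By Markov's inequality, (b) has probability $o(1)$.

**Event (c).** Condition on a set $W\subseteq[N]$ with $|W|\le L$. By (I), the edge count has mean $q\binom{|W|}2$ and variance at most $L^2=o(K^4)$. By Chebyshev's inequality, (c) has probability $o(1)$.

**Event (d).** Without any conditioning, the two fractions have the same mean. Each has variance at most $1/R$, which is $o(\delta^2)$ by (1). So (d) has probability $o(1)$.

Therefore $B$ errs with probability $o(1)$ under the null.

### 3.5 The planted case

Fix $S$. Let $\alpha$ and $\beta$ be the acceptance probabilities of $A$ in its true null and planted models, so $|\beta-\alpha|\ge\delta$. For a single run, define

- $\tilde\beta$, the probability that it accepts;
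- $\gamma_*$, the probability that it flags $*$;
- $\gamma_S$, the probability that it flags some vertex of $S$.

**Lemma 6.** $|\tilde\beta-\beta|\le\gamma_*+\gamma_S$.

*Proof.* Draw $(h,T)$ as in (F1), and independent $\mathrm{Bern}(q)$ bits $\xi_1,\xi_2,\dots$. Execute $A$ twice with the same internal coins.

In the first execution, answer the $i$-th query by $1$ if it lies inside $T$, and by $\xi_i$ otherwise. By (F1), this is the true planted model.

In the second, answer it by $1$ if it requests a pair inside $S$, and by $\xi_i$ otherwise. This has the law of a run.

Consider the first query $\{u,v\}$ whose answers differ. It does not fall under rule 5. Indeed, under that rule both images lie in $[N]$, so $\{u,v\}\subseteq T$ exactly when $\{h(u),h(v)\}\subseteq S$.

The second execution therefore answers $\xi_i$. Since the answers differ, $u,v\in T$, and both images lie in $S\cup\{*\}$. Rule 4 is impossible, because pairs inside $S$ are eligible. So one of rules 1–3 applies, and it flags an element of $S\cup\{*\}$. ∎

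There are now three cases.

**Case 1: $\gamma_*<\delta/4$ and $\gamma_S<\delta/4$.** Lemma 6 gives $|\tilde\beta-\alpha|\ge\delta/2$. By (I), (1) and Chebyshev's inequality, (d) holds with probability $1-o(1)$.

**Case 2: $\gamma_*\ge\delta/4$.** By (I) and (1),
$$\Pr[*\notin W]\le\exp(-R\delta/4)\le\exp(-s/4).$$
So (b) holds with probability $1-o(1)$.

**Case 3: $\gamma_S\ge\delta/4$.** Represent a run as in the second execution of Lemma 6, and take $\sigma$ as in (F2). Replacing $h$ by $\sigma\circ h$ leaves the transcript unchanged and applies $\sigma$ to the flags. So all vertices of $S$ are equally likely to be flagged, each with probability at least $\delta/(4K)$ per run. By (I) and (1),
$$\Pr[S\not\subseteq W]\le K\exp\Big(-\frac{R\delta}{4K}\Big)\le K\exp\Big(-\frac{s}{4K}\Big)=o(1),$$
because $s/K=(1+o(1))s^\eta$.

Condition on any $W\supseteq S$ for which (b) fails. By (I), the number of edges of $G_0$ inside $W$ has mean
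$$q\binom{|W|}2+(1-q)\binom K2$$
and variance at most $L^2=o(K^4)$. So (c) holds with probability $1-o(1)$.

In every case $B$ outputs "planted" with probability $1-o(1)$, uniformly in $S$. This proves Theorem 4. ∎

## 4. Proof of Theorem 1

**Upper bound on the advantage.** Take a planted clique instance of density $q/p$. Multiply each answer by an independent $\mathrm{Bern}(p)$ bit. This exactly simulates $G(n,q)$ under the null and $G(n,k,p,q)$ under the alternative. So it suffices to treat $p=1$.

We may assume $\varepsilon\le1$. If the advantage exceeded $n^\varepsilon\Delta\ge s^\varepsilon\Delta$ for infinitely many $n$, Theorem 4 would refute the conjecture.

**Matching algorithms.** These are the usual edge-count and degree tests. Assume $k\ge\sqrt n\log n$, so that $s^2\le n/\log^2n$.

First let $Q\le s^2$, so that $\Delta\le2\sqrt Q/s^2$. Query $Q$ disjoint pairs. Accept if the number of edges exceeds $j$, where $j$ is a mode of $\mathrm{Bin}(Q-1,q)$.

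Regard each pair inside $T$ as *forced* to be an edge with probability $(p-q)/(1-q)$, and as $\mathrm{Bern}(q)$ otherwise. Let $Y$ count the forced pairs among those queried. Then $\mathbb EY=\Theta(Q/s^2)$, $\mathbb EY\le1$ and $\mathbb E\binom Y2\le(\mathbb EY)^2/2$. Hence $\Pr[Y\ge1]\ge\mathbb EY/2$.

Given $Y=0$, the count has its null law. Given $Y\ge1$, the acceptance probability exceeds its null value by at least
$$(1-q)\Pr[\mathrm{Bin}(Q-1,q)=j]=\Omega(Q^{-1/2}).$$
So the advantage is $\Omega(\sqrt Q/s^2)$.

Now let $Q>s^2$, so that $\Delta\le2Q/s^3$. Put $\ell=\lceil Cs^2\log n\rceil=o(n)$ for a large constant $C$. If $Q<\ell$, the previous test with $\lfloor s^2\rfloor$ queries has advantage $\Omega(1/s)=\Omega(\Delta/\log n)$.

If $Q\ge\ell$, take $j=\min\{\lfloor Q/\ell\rfloor,\lfloor s\rfloor\}$ vertices and query each against a disjoint set of $\ell$ vertices. Accept if one of them has more than $q\ell+(p-q)\ell/(4s)$ neighbors there. By Chernoff bounds, each of the following has probability at most $n^{-2}$:

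- the test accepts under the null;
- the $\ell$-set contains fewer than $\ell/(2s)$ vertices of $T$;
- it contains at least that many, but a tested vertex of $T$ fails to exceed the threshold.

Some tested vertex lies in $T$ with probability at least $j/(2s)$. The advantage is therefore at least $j/(2s)-3n^{-2}=\Omega(\min\{1,\Delta\}/\log n)$. ∎

## 5. Arbitrary planted graphs

### Proof of Theorem 2

We plant the components $\Gamma_1,\Gamma_2,\dots$ one at a time. This uses the fact that Theorem 4 controls small advantages.

Let $P_i$ be the model in which the first $i$ components are planted, so $P_0=G(n,q)$. Let $\delta_i$ be the advantage of $A$ between $P_{i-1}$ and $P_i$. The total advantage is at most $\sum_i\delta_i$.

Put $s_i=\lfloor n/(2k_i)\rfloor$ and $n_i=k_is_i$. We build an algorithm $A_i$ for the partite clique problem with $k_i$ parts of size $s_i$. Identify the parts with the vertices of $\Gamma_i$. The algorithm chooses a uniform injection
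$$V(\Gamma_1)\sqcup\dots\sqcup V(\Gamma_{i-1})\sqcup[n_i]\longrightarrow[n].$$
It then runs $A$ and answers each query as follows.

- The image of an edge of an earlier component is answered by $1$.
- The image of a pair in $[n_i]$ whose parts are adjacent in $\Gamma_i$ is answered by querying that pair.
- Every other pair is answered by a fresh $\mathrm{Bern}(q)$ bit.

This simulates $P_{i-1}$ under the null and $P_i$ under the partite planted model. So $A_i$ has advantage $\delta_i$.

Under the null, condition on the placement of the earlier components. The transcript of $A$ is then independent of the placement of $[n_i]$. For large $n$, each query of $A$ is therefore passed on with probability at most
$$\frac{e_is_i^2}{\binom{n-|V(\Gamma)|}{2}}\le\frac{e_i}{k_i^2}.$$
So $A_i$ makes at most $Q_i=Qe_i/k_i^2\ge n_i^{-2}$ queries in expectation under the null.

For large $n$ we have $s_i\ge n/(4k_i)\ge n_i^{c/2}$ and $n/4\le n_i\le n/2$. Assume $\varepsilon\le 1$, and apply the partite case of Theorem 4 with $\varepsilon/2$. The conjecture gives
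$$\delta_i\le n^{\varepsilon/2}\left(\frac{\sqrt{Q_i}}{s_i^2}+\frac{Q_i}{s_i^3}\right)\le64\,n^{\varepsilon/2}\left(\frac{k_i\sqrt{Qe_i}}{n^2}+\frac{Qk_ie_i}{n^3}\right).$$
For large $n$ this holds for all $i$ simultaneously. Otherwise we could supply a violating index as advice for infinitely many $n$.

By Cauchy–Schwarz, $\sum_ik_i\sqrt{e_i}\le\sqrt{n\Lambda(\Gamma)}$. Writing $x=Q\Lambda(\Gamma)/n^3$, the total advantage is at most
$$\min\{1,\ 64n^{\varepsilon/2}(\sqrt x+x)\}\le n^\varepsilon\sqrt x$$
for large $n$. ∎

### When the bound is tight

Let $d_v$ denote degrees in $\Gamma$, and put
$$\Sigma(\Gamma)=\sum_{v:\ d_v\ge\sqrt n\log n}d_v^2 .$$
The degree-on-a-cut theorem of [H] says the following. If $m_d\ge1$ vertices have degree at least $d\ge C\sqrt{n\log n}$, then a polynomial-time test detects $\Gamma$ with vanishing error using $O(n^3\log^2n/(m_dd^2))$ queries.

Splitting degrees into dyadic ranges gives a level $d\ge\sqrt n\log n$ with $m_dd^2=\Omega(\Sigma(\Gamma)/\log n)$. So $\tilde O(n^3/\Sigma(\Gamma))$ queries suffice.

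**Corollary 7.** Under the hypotheses of Theorem 2, suppose $\Sigma(\Gamma)\ge n^{-o(1)}\Lambda(\Gamma)$. Then the polynomial-time query complexity of detecting $\Gamma$ is $n^{3\pm o(1)}/\Lambda(\Gamma)$, with or without adaptivity.

The corollary covers the following graphs, with no assumption on their internal structure.

- **Dense graphs.** Suppose $\Gamma$ has $k\ge n^{1/2+c}$ vertices and $e\ge k^2n^{-o(1)}$ edges. Vertices of degree at least $e/k$ carry at least half of the degree sum. So $\Sigma\ge e^2/k$, while $\Lambda\le ke$. The complexity is $n^{3\pm o(1)}/k^3$.
- **Dense bipartite graphs.** Suppose the sides have sizes $a\le b$, with $b\ge n^{1/2+c}$ and $e\ge ab\,n^{-o(1)}$. Vertices of degree at least $e/(2a)$ on the smaller side carry at least half of the edges. So $\Sigma\ge e^2/(4a)$, while $\Lambda\le2be$. The complexity is $n^{3\pm o(1)}/(ab^2)$.
- **Disjoint unions** of such graphs, with uniform $o(1)$ terms, since $\Sigma$ and $\Lambda$ are additive.

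I do not claim tightness for general sparse connected graphs.

## 6. Proof of Theorem 3

As in Section 4, it suffices to treat $p=1$ assuming PC$(q)$. We may take $\varepsilon\le1$.

Condition on the query set $M$, which is independent of the input and has $Q\le s^{3-\varepsilon}$ pairs. All estimates below are uniform in $M$. Let $H$ be the set of vertices of degree greater than $s$ in $M$. Then
$$|H|\le2s^{2-\varepsilon}.$$

Let $P$ be the law of the answers in the planted model. Let $P'$ be obtained from $P$ by replacing every answer on a pair not contained in $H$ by a fresh $\mathrm{Bern}(q)$ bit.

**Step 1: $P$ and $P'$ are close.** Order the vertices with $H$ first, followed by $v_1,\dots,v_\ell$. Let $J_j$ be the set of $M$-neighbors of $v_j$ that precede it, and let $d_j=|J_j|$. Then $d_j\le s$ and $\sum_jd_j\le Q$.

Reveal first the answers inside $H$. Then, for each $j$ in turn, reveal the answers between $v_j$ and $J_j$. Apply the chain rule for relative entropy. The first block contributes zero. By convexity, the contribution of block $j$ can only increase if we also condition on which vertices preceding $v_j$ lie in $T$.

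Under this conditioning, $v_j$ lies in $T$ with probability
$$\pi_j=\frac{|T\cap\{v_j,\dots,v_\ell\}|}{\ell-j+1}.$$
Put $a_j=|T\cap J_j|$. The likelihood ratio of block $j$ against independent $\mathrm{Bern}(q)$ bits is
$$1-\pi_j+\pi_jq^{-a_j}\,\mathbf 1\{\text{all answers between $v_j$ and $T\cap J_j$ are }1\}.$$
Its $\chi^2$-divergence is $\pi_j^2(q^{-a_j}-1)$. Relative entropy is at most $\chi^2$-divergence, so
$$\mathrm{KL}(P\|P')\le\sum_j\mathbb E\big[\pi_j^2(q^{-a_j}-1)\big].$$

Let $\lambda=1/q-1$, and expand
$$q^{-a_j}-1=\sum_{\emptyset\ne X\subseteq J_j}\lambda^{|X|}\,\mathbf 1\{X\subseteq T\}.$$
Expand $\pi_j^2$ as an average over ordered pairs from $\{v_j,\dots,v_\ell\}$, a set disjoint from $J_j$. Every fixed set $X$ satisfies $\Pr[X\subseteq T]\le s^{-|X|}$. Therefore
$$\mathbb E\big[\pi_j^2(q^{-a_j}-1)\big]\le\left(\frac1{s^2}+\frac1{s(\ell-j+1)}\right)\big((1+\lambda/s)^{d_j}-1\big).$$
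Since $d_j\le s$, the last factor is $O(d_j/s)$, and in particular $O(1)$. Summing over $j$,
$$\mathrm{KL}(P\|P')=O\left(\frac Q{s^3}+\frac{\log n}s\right)=o(1).$$
By Pinsker's inequality, $d_{\rm TV}(P,P')=o(1)$.

**Step 2: simulating $P'$.** Take a source instance of density $q$ with
$$K=\lceil s^{1-\varepsilon/2}\rceil,\qquad N=\lfloor Ks\rfloor .$$
Then $K\le N^{1/2-\Omega(1)}$ and $|H|=o(N)$. Since $s^2\le n$, also $|H|=o(n)$.

Map $H$ injectively into $[N]$. Answer pairs inside $H$ from the source, and all other pairs by fresh coins. Under the null this simulation is exact.

Under the alternative, it differs from $P'$ only in the law of the clique-membership indicators on $H$. In $P'$ these are drawn without replacement from an urn of $n$ balls, a fraction $1/s$ of them marked. In the simulation the urn has $N$ balls, a fraction $K/N$ of them marked.

Diaconis and Freedman [DF] proved that, for an urn of $m$ balls in two colors, the color sequences of $j$ draws with and without replacement are within $O(j/m)$ in total variation. So the two laws differ by at most
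$$O\left(\frac{|H|}n+\frac{|H|}N\right)+|H|\left|\frac KN-\frac1s\right|=o(1).$$

The simulation therefore preserves the advantage up to $o(1)$. By PC$(q)$, that advantage is $o(1)$. ∎
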